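\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\bF}{\mathbb{F}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\aP}{\mathcal{P}}
\newcommand{\NKr}{NK^{[r]}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\cofib}{cofib}
\DeclareMathOperator{\wdim}{wdim}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{cons}[thm]{Construction}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\makeatletter\let\c@equation\c@thm\makeatother
\newcommand{\term}[1]{\textit{#1}}

\begin{document}

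\title{The Nil-terms of rings of finite global dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We disprove Vogel's conjecture on the vanishing of Nil-terms for regular rings that need not be coherent. For every integer $n$, we construct a finitely presented algebra of finite global dimension that is $K_{n-1}$-regular but not $K_n$-regular. We calculate the classes by trace methods, and we show that they survive a process that makes the global dimension finite. We also construct a commutative ring of global dimension three with $NK_1\neq 0$, and show that three is the least possible dimension.
\end{abstract}

\maketitle

\section{Introduction}

For any ring $R$, the $K$-theory of $R[t]$ splits as the sum of $K(R)$ and the Nil-term $NK(R)$. Nil-terms and their twisted forms are the error terms in the Mayer--Vietoris sequences of algebraic $K$-theory, and many calculations begin by showing that they vanish. Bass, Heller and Swan and then Quillen did this for regular noetherian rings \cite{Bass,Quillen}. Gersten and Waldhausen weakened the noetherian hypothesis to coherence conditions \cite{Gersten,Waldhausen}.

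These arguments use d\'evissage in the category of finitely presented modules, and they need coherence to make that category abelian. Coherence is a restrictive condition: it fails for the group ring of a product of two nonabelian free groups. Around 1990, Vogel proposed a notion of regularity intended to do without it.

\begin{defn}[\cite{Vogel,Bihler1}]
A ring $R$ is \term{regular in the sense of Vogel} if every right $R$-module lies in the smallest class that contains the projective modules, is closed under filtered colimits, and has the two-out-of-three property for short exact sequences.
\end{defn}

Vogel's conjecture asserts that the reduced Nil groups of such a ring vanish, with coefficients in any bimodule that is flat on the left. It was announced in \cite{Vogel} with a proof that turned out to be incomplete; Bihler \cite{Bihler1,Bihler2} obtained partial results. Every ring of finite global dimension is regular in Vogel's sense. Taking the bimodule to be $R$, the conjecture therefore predicts that $NK_n(R)=0$ for $n\geq 1$ whenever $R$ has finite global dimension. The purpose of this paper is to show that this prediction fails, and that the first failure can occur in any degree.

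\begin{thm}\label{thm:main}
Let $k$ be a prime field and $n$ an integer. There is a finitely presented $k$-algebra $R$ of finite left and right global dimension such that $R$ is $K_{n-1}$-regular and $NK_n(R)$ is a countably infinite direct sum of copies of $k$. In particular, Vogel's conjecture is false.
\end{thm}

We locate the classes using trace methods. Blumberg and Mandell \cite{BM} show that in the category of cyclotomic spectra, the sphere $S$ corepresents $TC$ after completion, a spectrum $S_{TR}$ corepresents $TR$, and mapping spectra are homotopy equalizers. Since $S_{TR}$ is also the reduced $THH$ of the affine line, the Nil-term of a nilpotent extension of $\bF_p$-algebras with relative $THH$ equal to $X$ is the spectrum of cyclotomic maps from $S$ to $X\otimes S_{TR}$. In Section~\ref{sec:quiver} we calculate $TC(X\otimes S_{TR})$ to find, for each $n\geq 1$, a finite dimensional algebra whose Nil-terms start in degree $n$. (For $n=1$ the classical trace suffices; see Remark~\ref{rem:trace}.)

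These algebras have infinite global dimension. The next theorem repairs this without changing the Nil-terms in a range. We write $\NKr(R)$ for the reduced $K$-theory of $R[t_1,\dots,t_r]$.

\begin{thm}\label{thm:weak}
Let $k$ be $\bZ$ or a countable field, let $A$ be a countable $k$-algebra, and let $d\geq 2$. There is a countable $k$-algebra $R$ of weak global dimension at most $d$, and of left and right global dimension at most $d+1$, such that
\[
\NKr_j(R)\cong \NKr_j(A)\qquad\text{for all $j<d$ and all $r\geq 1$.}
\]
If $k$ is a prime field and $A$ is recursively presented, then $R$ can be taken to be recursively presented.
\end{thm}

Thus finite global dimension places no restriction on the Nil groups of a countable ring below any given degree. We obtain finite presentations from the following theorem, at the cost of a bounded increase in dimension.

\begin{thm}\label{thm:fp}
Let $R$ be a recursively presented algebra over a prime field, of weak global dimension at most $d$. There is a finitely presented algebra $B$ over the same field, of left and right global dimension at most $d+9$, with $\NKr(B)\simeq \NKr(R)$ for all $r\geq 1$.
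\end{thm}

The conjecture also fails for commutative rings.

\begin{thm}\label{thm:comm}
Every countable commutative $\bQ$-algebra embeds in a countable commutative $\bQ$-algebra of weak global dimension at most $2$. In particular, there is a commutative ring of global dimension $3$ that has a nonzero nilpotent element and has $NK_1\neq 0$.
\end{thm}

For $NK_1$ the dimensions in Theorems~\ref{thm:weak} and~\ref{thm:comm} are optimal; see Proposition~\ref{prop:sharp}. We do not produce group rings, and we leave the conjecture open for those.

\bigskip

The closest earlier results known to us, besides those above, are the following. Lenzing \cite{Lenzing} showed that nilpotent elements in a noetherian ring of finite global dimension are sums of commutators. Osofsky \cite{Osofsky} constructed a commutative local ring of finite global dimension with zero divisors. The idea of lowering global dimension by adjoining projective modules is Auslander's \cite{Auslander}; his rings are artinian and so have no Nil-terms. The calculation in Section~\ref{sec:quiver} follows the method of Hesselholt and Madsen \cite{HM1,HM2}, and the iteration in the appendix is modeled on Hochster's method of modifications \cite{Hochster}.

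\section{Review of Nil-terms and cyclotomic spectra}

This section collects the results that we quote. Rings are associative and unital. We write $\aP(C)$ for the category of finitely generated projective right $C$-modules, $P^*=\Hom_C(P,C)$, and $\wdim C$ for the weak global dimension. An algebra over a prime field is \term{recursively presented} if it has a presentation with countably many generators and a recursively enumerable set of relations. A spectrum is \term{$n$-connective} if its homotopy groups vanish below degree $n$.

\begin{thm}[Jensen \cite{Jensen}]\label{thm:jensen}
The left and right global dimensions of a countable ring $R$ are at most $\wdim R+1$.
\end{thm}

Throughout, $K$ denotes nonconnective $K$-theory.

\begin{defn}
For a ring or differential graded ring $R$, let $\NKr(R)$ be the fiber of the map $K(R[t_1,\dots,t_r])\to K(R)$ that sets the variables to zero, and let $NK=NK^{[1]}$. We call these spectra the \term{Nil-terms} of $R$. We say that $R$ is \term{$K_n$-regular} if $\NKr_n(R)=0$ for all $r$.
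\end{defn}

The Nil-terms are Morita invariant, commute with filtered colimits, and take exact sequences of categories of perfect complexes to fiber sequences \cite[\S 9]{BGT}. We need three further facts about them.

\begin{thm}\label{thm:facts}
\
\begin{enumerate}
\item[(i)] The Nil-terms vanish for regular noetherian rings, for free associative algebras over a field $k$, and for $k[F\times F]$ with $F$ a free group of finite rank \cite{Quillen,Gersten,Waldhausen}.
\item[(ii)] If a map of connective ring spectra has $d$-connective fiber, $d\geq 1$, then the induced map on $K$-theory has $(d+1)$-connective fiber \textup{(}Waldhausen; see \cite[2.4]{LT}\textup{)}.
\item[(iii)] If $P\to A$ is a surjection of rings and $P$ is regular noetherian, then $\NKr_j(P\times_AP)\cong \NKr_{j+1}(A)$ for $j\leq 0$.
\end{enumerate}
\end{thm}

In (i), the cited theorems hold over any regular noetherian coefficient ring, and negative degrees follow by adjoining Laurent variables. Part (iii) is immediate from (i) and the Mayer--Vietoris sequence of a Milnor square \cite[XII.8.3]{Bass}.

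We now fix a prime $p$ and let $\bT$ denote the circle group. We only use bounded below $p$-cyclotomic spectra, and we take them in the form of \cite{NS}: a spectrum $Y$ with a $\bT$-action and an equivariant Frobenius map $\varphi\colon Y\to Y^{tC_p}$. We write $\otimes$ for the smash product. Blumberg and Mandell \cite[1.4, \S 5]{BM} identify $TC$ with the mapping spectrum out of the sphere and describe mapping spectra as homotopy equalizers. In the formulation of \cite[\S II.4]{NS}, this gives equivalences after $p$-completion
\begin{equation}\label{eq:TC}
TC(Y)\simeq F_{Cyc}(S,Y)\simeq
\fib\bigl(\varphi^{h\bT}-\mathrm{can}\colon Y^{h\bT}\to Y^{t\bT}\bigr).
\end{equation}
From now on $TC$ is implicitly $p$-completed. It is an exact functor, and it lowers connectivity by at most one \cite[\S 2]{CMM}. When $\varphi$ is null, \eqref{eq:TC} and the norm sequence give
\begin{equation}\label{eq:null}
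TC(Y)\simeq (\Sigma Y_{h\bT})^{\wedge}_p.
\end{equation}

The object corepresenting $TR$ in \cite[\S 6]{BM} is
\[
S_{TR}=\bigvee_{m\geq 1}\Sigma^\infty_+\bT/C_m.
\]
It is the reduced summand of $THH(S[t])$; see \cite{HM1,McCandless}. We write $S^{[r]}$ for the reduced summand of $THH(S[t_1,\dots,t_r])$. This is a connective cyclotomic spectrum, and $S^{[1]}=S_{TR}$.

\begin{prop}\label{prop:nil}
Let $A$ be an algebra over a prime field $k$ and let $J$ be a nilpotent ideal with $A/J$ regular noetherian. Let $X$ be the fiber of $THH(A)\to THH(A/J)$. Then
\[
\NKr(A)\simeq
\begin{cases}
TC(X\otimes S^{[r]})& k=\bF_p,\\
\Sigma (X\otimes S^{[r]})_{h\bT}& k=\bQ.
\end{cases}
\]
\end{prop}

\begin{proof}
Since $A/J$ has no Nil-terms, $\NKr(A)$ is the reduced summand of the relative $K$-theory of the ideal $J[t_1,\dots,t_r]$. The corresponding summand of relative $THH$ is $X\otimes S^{[r]}$. For $k=\bQ$, Goodwillie's theorem \cite{Goodwillie} identifies the relative $K$-theory of a nilpotent ideal with the suspension of relative cyclic homology. For $k=\bF_p$, McCarthy's theorem \cite{McCarthy} identifies its $p$-completion with relative $TC$. The completion has no effect, because each relative $K$-group is annihilated by a power of $p$ \cite[Theorem~A]{GH}.
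\end{proof}

\section{Algebras whose Nil-terms begin in a given degree}\label{sec:quiver}

In this section $k$ is a prime field. We produce the algebras to which Theorem~\ref{thm:weak} will be applied.

\begin{cons}\label{cons:An}
For $n\geq 1$, let $A_n$ be the path algebra over $k$ of the oriented cycle with $n$ vertices, modulo the paths of length two. In particular, $A_1=k[\epsilon]/(\epsilon^2)$. For $n\leq 0$, define a finitely generated commutative $k$-algebra by downward induction as $A_n=P\times_{A_{n+1}}P$, where $P\to A_{n+1}$ is a surjection from a polynomial ring in finitely many variables.
\end{cons}

All of these algebras are finitely presented.

\begin{thm}\label{thm:An}
For every integer $n$, the spectra $\NKr(A_n)$ are $n$-connective, and $NK_n(A_n)\cong\bigoplus_{m\geq 1}k$.
\end{thm}

\begin{proof}
By Theorem~\ref{thm:facts}(iii), we may assume that $n\geq 1$. Let $J$ be the ideal spanned by the arrows, so that $J^2=0$ and $A_n/J=k^n$, and let $X$ be as in Proposition~\ref{prop:nil}.

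The algebra $A_n$ is Morita equivalent to the linearization of a category $\Pi$ enriched in pointed sets, whose nonzero morphisms are the identities and the arrows $x_1,\dots,x_n$. Hence $THH(A_n)\simeq THH(k)\otimes\Sigma^\infty N^{cy}\Pi$. The cyclic bar construction $N^{cy}\Pi$ splits as a wedge according to the number of arrows in a simplex, and this number is a multiple of $n$. We obtain
\[
X\simeq\bigvee_{m\geq 1}X_m,
\]
where $X_m$ comes from the simplices with $mn$ arrows. The Frobenius carries $X_m$ to $X_{pm}^{tC_p}$.

A nondegenerate simplex has no identity entry except possibly the initial one. The $m$th summand of $N^{cy}\Pi$ therefore has cells only in dimensions $mn-1$ and $mn$, and $X_m$ is $(mn-1)$-connective. For $m=1$, the cells in each of the two dimensions are indexed by the $n$ rotations of the word $x_1\cdots x_n$. The boundary map is $1-\tau$, where $\tau$ is rotation multiplied by $(-1)^{n-1}$. Since $\tau^n=1$, its cokernel is $\bZ$. Thus $\pi_{n-1}X_1\cong k$, and
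\begin{equation}\label{eq:bottom}
\pi_n\Sigma(X_1\otimes S_{TR})_{h\bT}\cong \pi_{n-1}X_1\otimes\pi_0S_{TR}\cong\bigoplus_{m\geq 1}k.
\end{equation}
For $k=\bQ$ the theorem now follows from Proposition~\ref{prop:nil}.

For $k=\bF_p$, filter $X$ by the cyclotomic spectra $X_{\geq m}=\bigvee_{i\geq m}X_i$. The quotient $X_{\geq m}/X_{\geq m+1}$ is $X_m$ with null Frobenius, and the Frobenius remains null after smashing with $S^{[r]}$. By \eqref{eq:null} we have fiber sequences
\[
TC(X_{\geq m+1}\otimes S^{[r]})\to TC(X_{\geq m}\otimes S^{[r]})\to
\Sigma(X_m\otimes S^{[r]})_{h\bT}.
\]
The last term needs no completion, since $X_m$ is a bounded below $H\bF_p$-module, and it is $mn$-connective. The connectivity of $TC(X_{\geq m}\otimes S^{[r]})$ tends to infinity with $m$, so downward induction shows that this spectrum is $mn$-connective. The case $m=1$ is the first assertion. The case $m=2$ shows that $\pi_nTC(X\otimes S_{TR})$ is the group \eqref{eq:bottom}.
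\end{proof}

\section{Attaching a projective module}

All of our noncommutative rings are built by repeating one operation, which adjoins a projective module with prescribed maps to and from the old ones. Here we describe the operation and determine its effect on Nil-terms and on weak dimension. Let $k$ be $\bZ$ or a field.

\begin{cons}\label{cons:attach}
Let $C$ and $D$ be $k$-algebras, $M$ a $(D,C)$-bimodule, $N$ a $(C,D)$-bimodule, and $\langle-,-\rangle\colon N\otimes_DM\to C$ a map of $C$-bimodules. Let
\[
B=\begin{pmatrix}C&N\\ M&D\oplus (M\otimes_CN)\end{pmatrix}
\]
with matrix multiplication. The products $N\times M\to C$ and $M\times N\to M\otimes_CN$ are the pairing and the tensor product, the algebras $C$ and $D$ act through the given module structures, and
\begin{gather*}
(m\otimes n)m'=m\langle n,m'\rangle,\qquad n'(m\otimes n)=\langle n',m\rangle n,\\
(m\otimes n)(m'\otimes n')=m\langle n,m'\rangle\otimes n'.
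\end{gather*}
We say that $B$ is obtained from $C$ by \term{attaching} $(D,M,N)$.
\end{cons}

Let $e\in B$ be the unit of $C$. The functor $-\otimes_CeB$ is fully faithful, and we use it to regard $\aP(C)$ as a subcategory of $\aP(B)$. Every object of $\aP(B)$ is a summand of a sum of an object of $\aP(C)$ and copies of $Z=(1-e)B$. For $P\in\aP(C)$ we have
\begin{equation}\label{eq:hom}
\begin{gathered}
\Hom(P,Z)=\Hom_C(P,M),\qquad \Hom(Z,P)=P\otimes_CN,\\
\End(Z)=D\oplus(M\otimes_CN).
\end{gathered}
\end{equation}

\begin{prop}\label{prop:K}
Let $B$ be obtained from $C$ by attaching $(D,M,N)$.
\begin{enumerate}
\item[(i)] If $\Tor^C_j(M,N)=0$ for all $j\geq 1$, then $\NKr(B)\simeq\NKr(C)\vee\NKr(D)$.
\item[(ii)] Let $d\geq 2$. If $D=k$ and $\Tor^C_j(M,N)=0$ for $1\leq j\leq d-2$, then $\NKr_j(C)\to\NKr_j(B)$ is an isomorphism for $j<d$.
\end{enumerate}
\end{prop}

\begin{proof}
The quotient of $\Perf(B)$ by $\Perf(C)$ is generated by the image of $Z$. Let $\Gamma$ be the endomorphism differential graded ring of this image. The projection of $Z$ to the localizing subcategory generated by $eB$ is $Ze\otimes^L_CeB=M\otimes_C^LeB$. By the Neeman--Thomason localization theorem (see \cite{NR}), we have an exact sequence $\Perf(C)\to\Perf(B)\to\Perf(\Gamma)$, and
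\[
\Gamma\simeq\cofib\bigl(M\otimes^L_CN\to D\oplus(M\otimes_CN)\bigr).
\]
Therefore $\Gamma$ is connective, with
\[
\pi_0\Gamma=D,\qquad \pi_1\Gamma=0,\qquad \pi_{j+1}\Gamma=\Tor^C_j(M,N)\quad(j\geq 1).
\]
These constructions commute with adjoining polynomial variables, so we have a fiber sequence $\NKr(C)\to\NKr(B)\to\NKr(\Gamma)$.

In case (i), $\Gamma\simeq D$, and the functor $-\otimes^L_DZ$ splits the sequence. In case (ii), the map $\Gamma\to k$ has $d$-connective fiber. By Theorem~\ref{thm:facts}, $\NKr(\Gamma)$ is then $(d+1)$-connective, and the long exact sequence gives the result.
\end{proof}

Note that the hypothesis on $\Tor$ in (ii) is vacuous when $d=2$.

\begin{prop}\label{prop:dim}
Let $B$ be obtained from $C$ by attaching $(D,M,N)$, with $M$ flat as a right $C$-module. Then $\wdim B\leq\wdim C+\wdim D+2$.
\end{prop}

\begin{proof}
Let $c=\wdim C$. Since $Be=C\oplus M$ is flat over $C$, the functor $Be\otimes_C-$ is exact. It also preserves flat modules, so its values have flat dimension at most $c$. This applies to $BeB\cong Be\otimes_CeB$. Hence $D=B/BeB$ has flat dimension at most $c+1$ as a left $B$-module, and every left $D$-module has flat dimension at most $c+1+\wdim D$ over $B$. For any left $B$-module $E$, the kernel and cokernel of $Be\otimes_CeE\to E$ are annihilated by $e$, so they are $D$-modules. The bound follows.
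\end{proof}

The following special case lets us factor a map through a new object while preserving a relation on each side.

\begin{cons}\label{cons:factor}
Let
\[
X'\xrightarrow{\,h\,}X\xrightarrow{\,f\,}Y\xrightarrow{\,g\,}Y'
\]
be a complex in $\aP(C)$. Let $M=\coker h$ and $N=\coker(g^*\colon Y'^*\to Y^*)$. The formula $\langle\eta,x\rangle=\eta(fx)$ defines a pairing $N\otimes_kM\to C$, because $fh=0$ and $gf=0$. Attach $(k,M,N)$. Using \eqref{eq:hom}, let $b\colon X\to Z$ correspond to the projection $X\to M$, and let $a\colon Z\to Y$ correspond to the image of $\mathrm{id}_Y\in Y\otimes_CY^*$ in $Y\otimes_CN$. Then
\[
ab=f,\qquad ga=0,\qquad bh=0,
\]
and for $P\in\aP(C)$ the sequence
\begin{equation}\label{eq:right}
\Hom(Y',P)\to\Hom(Y,P)\to\Hom(Z,P)\to 0
\end{equation}
is exact.
\end{cons}

\begin{rem}\label{rem:trace}
A $k$-linear trace $\theta\colon C\to k$ extends to any attachment. We set $\theta(m\otimes n)=\theta\langle n,m\rangle$, and let $\theta$ vanish on $D$, $M$ and $N$. Starting from $A_1$, it follows that $\epsilon$ never becomes a sum of commutators. For any ring $R$, the formula $(1+tU)G\mapsto\operatorname{tr}U$, with $G\in GL(R)$, defines a homomorphism $GL(R[t]/t^2)\to R/[R,R]$. This gives a direct proof that the class of $1+\epsilon t$ in $NK_1$ survives every attachment.
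\end{rem}

\section{Rings of finite weak dimension}

We now prove Theorem~\ref{thm:weak}. The first step is a criterion for finite weak dimension that mentions only finitely generated projective modules and does not ask for any complex to be exact.

\begin{defn}
Let $X=(X_{d+1}\to\cdots\to X_0)$ be a complex in $\aP(R)$, with $d\geq 2$. A \term{shortening} of $X$ is a chain map from $X$ to a complex
\[
0\to Z_d\to\cdots\to Z_2\to X_1\to X_0
\]
in $\aP(R)$ that is the identity in degrees $0$ and $1$.
\end{defn}

\begin{lem}\label{lem:criterion}
If every complex $X_{d+1}\to\cdots\to X_0$ in $\aP(R)$ has a shortening, then $\wdim R\leq d$. It suffices to consider complexes of free modules.
\end{lem}

\begin{proof}
It is enough to show that $\Tor_{d+1}^R(E,L)=0$ for every finitely presented right module $E$ and every left module $L$. Choose a free resolution $F$ of $E$ with $F_0$ and $F_1$ finitely generated. A cycle in $F_{d+1}\otimes_RL$ lies in $X\otimes_RL$ for some subcomplex $X\subset F$ that is spanned by finitely many basis elements, lies in degrees at most $d+1$, and contains $F_0$ and $F_1$.

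Let $X\to Z$ be a shortening. Since $F$ is a resolution, the identity in degrees $0$ and $1$ extends to a chain map $Z\to F$, and the composite $X\to Z\to F$ is homotopic to the inclusion. As $Z_{d+1}=0$, the given cycle is a boundary.
\end{proof}

\begin{prop}\label{prop:shorten}
Let $C$ be a $k$-algebra and $X=(X_{d+1}\to\cdots\to X_0)$ a complex in $\aP(C)$, with $d\geq 2$. After $d-1$ applications of Construction~\ref{cons:factor}, we obtain a $k$-algebra $C'$ such that $X$ has a shortening in $\aP(C')$ and $\NKr_j(C)\to\NKr_j(C')$ is an isomorphism for $j<d$.
\end{prop}

\begin{proof}
Write $\partial$ for the differential of $X$. Set $C^{(1)}=C$, $Z_0=X_0$, $Z_1=X_1$, $a_1=\partial$, and $b_1=\mathrm{id}$. For $2\leq i\leq d$, define $C^{(i)}$ by applying Construction~\ref{cons:factor} over $C^{(i-1)}$ to the complex
\[
X'\longrightarrow X_i\xrightarrow{\,b_{i-1}\partial\,}Z_{i-1}\xrightarrow{\,a_{i-1}\,}Z_{i-2}.
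\]
Here $X'=0$ for $i<d$, and the first map is $\partial\colon X_{d+1}\to X_d$ for $i=d$. We get an object $Z_i$ and maps $b_i\colon X_i\to Z_i$ and $a_i\colon Z_i\to Z_{i-1}$ with
\[
a_ib_i=b_{i-1}\partial,\qquad a_{i-1}a_i=0,\qquad b_d\partial=0.
\]
The first identity shows that the sequence used at the next step is again a complex. Together the identities say that $b$ is a shortening over $C'=C^{(d)}$.

For $i<d$, the module $M=X_i$ is projective, so the $i$th step does not change the Nil-terms, by Proposition~\ref{prop:K}(i). It remains to check the hypothesis of Proposition~\ref{prop:K}(ii) at the last step. We may assume that $d\geq 3$.

We claim that for $1\leq i<d$ and every $P\in\aP(C^{(i)})$, the complex
\begin{equation}\label{eq:cochain}
\Hom(Z_0,P)\to\Hom(Z_1,P)\to\cdots\to\Hom(Z_i,P)
\end{equation}
is exact at the terms numbered $1,\dots,i-1$. This is vacuous for $i=1$. For $i\geq 2$ and $P\in\aP(C^{(i-1)})$, it follows from the inductive hypothesis and \eqref{eq:right}. The only other case to consider is $P=Z_i$. By \eqref{eq:hom}, composition with $b_i$ gives a map $\Hom(Z_l,X_i)\to\Hom(Z_l,Z_i)$ that is bijective for $l<i$ and injective for $l=i$. This reduces the case $P=Z_i$ to the case $P=X_i$, and proves the claim.

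Now let $M$ and $N$ be the modules used in the last step. Taking $i=d-1$ and $P=C^{(d-1)}$ in \eqref{eq:cochain}, we see that
\[
Z_0^*\to Z_1^*\to\cdots\to Z_{d-1}^*\to N\to 0
\]
is the beginning of a projective resolution. For $1\leq j\leq d-2$, the group $\Tor_j(M,N)$ is therefore the cohomology of $\Hom(Z_\bullet,M)$ at the term numbered $d-1-j\geq 1$.

For $P$ in the original category $\aP(C)$, repeated use of \eqref{eq:right} gives
\begin{gather*}
\Hom(Z_2,P)=\coker\bigl(\Hom(Z_0,P)\to\Hom(Z_1,P)\bigr),\\
\Hom(Z_l,P)=0\qquad(3\leq l\leq d-1).
\end{gather*}
The $Z_l$ are projective, so both statements pass to cokernels in the variable $P$. They therefore hold for $M=\coker(X_{d+1}\to X_d)$. Thus $\Hom(Z_\bullet,M)$ has no cohomology in positive degrees, as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:weak}]
We construct a sequence of countable algebras
\[
A=C_0\subset C_1\subset C_2\subset\cdots,
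\]
each obtained from the previous one by Proposition~\ref{prop:shorten}. Each $C_i$ is a corner of $C_{i+1}$. There are only countably many complexes over each $C_i$ up to isomorphism, so by a diagonal enumeration we can arrange that every one of them is shortened at some later stage.

Let $R=k\oplus\bigcup_iC_i$ be the unitalization of the union. Then $R$ is the union of the unital subalgebras $k\oplus C_i\cong k\times C_i$. Since $k$ has no Nil-terms,
\[
\NKr_j(R)\cong\operatorname{colim}_i\NKr_j(C_i)\cong\NKr_j(A)\qquad(j<d).
\]

Any complex $X_{d+1}\to\cdots\to X_0$ in $\aP(R)$ is extended from some $k\times C_i$. It is then the sum of a complex coming from $C_i$ and a complex coming from $k$. The first has a shortening by construction. For the second, we work over $k$ and take $Z_2=\ker(X_1\to X_0)$, which is finitely generated and free, and $Z_l=0$ for $l>2$. Lemma~\ref{lem:criterion} gives $\wdim R\leq d$, and Theorem~\ref{thm:jensen} gives the bound on global dimension.

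Finally, suppose that $k$ is a prime field and $A$ is recursively presented. Represent projective modules by idempotent matrices. Construction~\ref{cons:factor} freely adjoins an orthogonal idempotent and the entries of $a$ and $b$, subject to finitely many relations: those specifying the sources and targets of $a$ and $b$, and $ab=f$, $ga=0$, $bh=0$. Indeed, these relations present $M$ and $N$, and $M\otimes_CN$ has no relations beyond those forced by associativity. The tuples of matrices that define complexes over a recursively presented algebra form a recursively enumerable set. The diagonal enumeration can therefore be carried out effectively, and it yields a recursive presentation of $R$.
\end{proof}

Taking $A=A_1$ and $d=2$ gives a ring with $NK_1\neq 0$, of weak dimension at most $2$ and global dimension at most $3$. We end the section by showing that neither number can be lowered.

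\begin{prop}\label{prop:sharp}
If $R$ has right global dimension at most $2$, or if $\wdim R\leq 1$, then $NK_1(R)=0$.
\end{prop}

\begin{proof}
By Higman's linearization trick \cite[XII.5]{Bass}, $NK_1(R)$ is generated by the classes $[1-tf]$, where $f$ is a nilpotent endomorphism of a finitely generated free module $P$. Suppose that $f^m=0$ with $m\geq 2$, and let $L=\ker f^{m-1}$. Then $L$ contains the finitely generated module $f(P)$.

We claim that there are a finitely generated free module $F$ and maps $i\colon f(P)\to F$ and $q\colon F\to L$ such that $qi$ is the inclusion. Under the first hypothesis, $L$ is a second syzygy and so is projective. We write it as a summand of a free module and project onto the finitely many coordinates met by $f(P)$. Under the second hypothesis, $P/L$ is a submodule of $P$ and so is flat. There is then a map $q\colon P\to L$ fixing any given finite subset of $L$ \cite[4.23]{Lam}, and we take $F=P$.

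Let $b=if\colon P\to F$, and let $a\colon F\to P$ be $q$ followed by the inclusion. Then $ab=f$ and $(ba)^{m-1}=if^{m-1}a=0$. Since $[1-tab]=[1-tba]$ in $K_1(R[t])$, induction on $m$ shows that $[1-tf]$ is trivial.
\end{proof}

\section{Finitely presented algebras}

In this section $k$ is a prime field. We prove Theorem~\ref{thm:fp} with two more attachments: the first makes the algebra finitely generated, and the second makes it finitely presented. The second also requires us to pass to a tensor algebra, which we control as follows.

\begin{lem}\label{lem:tensor}
Let $C$ be a $k$-algebra and $L$ a right $C$-module. Let $C'$ be the tensor algebra over $C$ of the bimodule $W=C\otimes_kL$. Then $\wdim C'\leq\wdim C+1$ and $\NKr(C')\simeq\NKr(C)$.
\end{lem}

\begin{proof}
Since $W$ is free as a left $C$-module, so is $C'$. A right $C'$-module induced from $C$ therefore has flat dimension at most $\wdim C$. The first statement now follows from the standard exact sequence
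\[
0\to E\otimes_CW\otimes_CC'\to E\otimes_CC'\to E\to 0
\]
for a right $C'$-module $E$.

For the second, let $T$ be the tensor algebra of $L$ over $k$. Form $B$ from $T$ by attaching $(C,\,C\otimes_kT,\,T\otimes_kL)$, with pairing given by the multiplication $T\otimes_kL\otimes_kT\to T$. The second diagonal entry of $B$ is
\[
C\oplus (C\otimes_kT\otimes_kL)=C'.
\]
As $C\otimes_kT$ is free over $T$ and $T$ is a free algebra, Proposition~\ref{prop:K}(i) gives $\NKr(B)\simeq\NKr(C)$.

On the other hand, $C\otimes_kT$ is the free left $C'$-module on $1\otimes 1$. Multiplication in $B$ therefore identifies $(T\otimes_kL)\otimes_{C'}(C\otimes_kT)$ with the augmentation ideal of $T$. Interchanging the two diagonal entries, we see that $B$ is also obtained from $C'$ by attaching $(k,\,T\otimes_kL,\,C\otimes_kT)$. Proposition~\ref{prop:K}(i) applies again and gives $\NKr(B)\simeq\NKr(C')$.
\end{proof}

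We use group theory to compress the relations. The next lemma combines two classical results.

\begin{lem}\label{lem:group}
Let $\Phi$ be a free group of finite rank and $\Lambda$ the normal closure of a recursively enumerable subset. There are a free group $F$ of finite rank, an embedding of $\Phi$ in $G=F\times F$, and a finitely generated subgroup $H\leq G$ with $H\cap\Phi=\Lambda$.
\end{lem}

\begin{proof}
By Higman's embedding theorem \cite{Higman}, $\Phi/\Lambda$ embeds in a finitely presented group $Q$. Extend $\Phi\to Q$ to a surjection $F\to Q$, where $F$ has finite rank and contains $\Phi$ as a free factor. Following Mihailova \cite{Mihailova}, let $H=F\times_QF$. This group is generated by the diagonal and the elements $(w,1)$, for $w$ in a finite set of relators of $Q$. Embed $\Phi$ in the first factor of $G$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fp}]
Let $c_0=1,c_1,c_2,\dots$ be the generators in a recursive presentation of $R$. Form $R_1$ from $R$ by attaching $(k[s],\,k[s]\otimes_kR,\,R\otimes_kk[s])$, with the pairing
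\[
R\otimes_kk[s]\otimes_kR\to R,\qquad x\otimes s^i\otimes y\mapsto xc_iy.
\]
Write $\mu_1\in M$ and $\nu_1\in N$ for the elements $1\otimes 1$. Then $c_i=\nu_1s^i\mu_1$, so $R_1$ is generated by $s$, $\mu_1$ and $\nu_1$. Substituting these expressions in the relations of $R$ gives a recursive presentation of $R_1$, once we add the finitely many relations that place the generators in their matrix entries. By Propositions~\ref{prop:K} and~\ref{prop:dim}, $R_1$ has the same Nil-terms as $R$, and $\wdim R_1\leq d+3$.

We next rewrite the relations as group relations. Let $C=M_3(R_1)$ and $C_0=M_3(k\langle y_1,y_2,y_3\rangle)$, so that $C$ is a quotient of $C_0$. The algebra $C_0$ is finitely presented, and it is generated by the elementary matrices $e_{ij}(1)$ and $e_{ij}(y_l)$. Let $\Phi$ be the free group on these matrices. Because $k$ is a prime field, we may take the defining relations $f$ of $R_1$ to have integer coefficients. The Steinberg relations then effectively express each $e_{12}(f)$ as a word $w_f\in\Phi$. If $\Lambda$ is the normal closure of the $w_f$, then $C$ is the quotient of $C_0$ by the relations $w=1$ for $w\in\Lambda$.

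Choose $G$ and $H$ as in Lemma~\ref{lem:group}. The $\Phi$-orbit of the trivial coset in $H\backslash G$ is $\Phi/\Lambda$, so we have a decomposition of right $C$-modules
\[
k[H\backslash G]\otimes_{k[\Phi]}C=C\oplus L,
\]
where $L$ comes from the other orbits. Let $C'$ be the tensor algebra of Lemma~\ref{lem:tensor}, and let $\lambda\colon C\oplus L\to C'$ be the right $C$-linear map $(c,\ell)\mapsto c+1\otimes\ell$. Form $B$ from $C'$ by attaching
\[
D=k[G],\qquad M=k[G]\otimes_{k[\Phi]}C',\qquad N=C'\otimes_kk[H\backslash G],
\]
with the pairing $\langle x\otimes Hg,\ g'\otimes y\rangle=x\,\lambda(Hgg'\otimes 1)\,y$.

The module $M$ is free over $C'$. The algebra $k[G]$ has global dimension at most $2$ and has no Nil-terms. By Lemma~\ref{lem:tensor} and Propositions~\ref{prop:K} and~\ref{prop:dim}, $B$ has the same Nil-terms as $R$, and $\wdim B\leq d+8$. Theorem~\ref{thm:jensen} gives the bound on global dimension.

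It remains to find a finite presentation. Let $B'$ be the universal $k$-algebra equipped with an idempotent $e$, unital algebra maps $C_0\to eB'e$ and $k[G]\to(1-e)B'(1-e)$, and elements $\mu\in(1-e)B'e$ and $\nu\in eB'(1-e)$ satisfying
\[
\nu\mu=e,\qquad x\mu=\mu x\quad(x\in\Phi),\qquad \nu h=\nu\quad(h\in H).
\]
In the middle relation, $x$ acts through $k[G]$ on the left and through $C_0$ on the right. It is enough to impose these relations on generators of $\Phi$ and $H$, so $B'$ is finitely presented. Sending $\mu$ to $1\otimes 1\in M$ and $\nu$ to $1\otimes H\in N$ defines a homomorphism $B'\to B$. It is surjective, since the elements $\nu g\mu$ map to generators of $C'$ over $C$.

For $w\in\Lambda=H\cap\Phi$, we have in $eB'e$
\[
w=\nu\mu w=\nu w\mu=\nu\mu=e.
\]
Thus $C_0\to eB'e$ factors through $C$. The formula $Hg\otimes c\mapsto\nu g\mu c$ defines a right $C$-linear map $C\oplus L\to eB'e$ that agrees with this factorization on $C$. It induces an algebra map $C'\to eB'e$. Together with $g\otimes y\mapsto g\mu y$ on $M$ and $x\otimes Hg\mapsto x\nu g$ on $N$, this defines a homomorphism $B\to B'$. The composite $B'\to B\to B'$ fixes the generators, so $B'\cong B$.
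\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Theorem~\ref{thm:weak} to the algebra $A_n$ of Construction~\ref{cons:An} with $d=\max(2,n+1)$, and apply Theorem~\ref{thm:fp} to the result. We obtain a finitely presented algebra of global dimension at most $d+9$ whose Nil groups agree with those of $A_n$ through degree $n$. These groups are given by Theorem~\ref{thm:An}.
\end{proof}

\appendix

\section{A commutative form of the factorization construction}

Construction~\ref{cons:factor} does not preserve commutativity. In characteristic zero, we can instead adjoin two generic matrices and use invariant theory to see that nothing is lost.

\begin{lem}\label{lem:comm}
Let $C$ be a commutative $\bQ$-algebra and let
\[
X'\xrightarrow{\,h\,}X\xrightarrow{\,f\,}Y\xrightarrow{\,g\,}Y'
\]
be a complex of finitely generated free $C$-modules. There is a finitely generated commutative $C$-algebra $C'$ such that $C\to C'$ is split injective as a map of $C$-modules, and over $C'$ the map $f$ factors as $ab$ through a finitely generated free module, with $ga=0$ and $bh=0$.
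\end{lem}

\begin{proof}
Let $M=\coker h$ and $N=\coker g^*$, and let $\beta\colon M\otimes_CN\to C$ be the pairing induced by $f$. Let $q$ be the rank of $X$, and let $V=\bQ^q$, with basis $v_i$ and dual basis $v_i^*$. Consider the $C$-algebras
\[
U=\Sym_C(M\otimes_CN),\qquad
U'=\Sym_C\bigl((M\otimes_\bQ V)\oplus(N\otimes_\bQ V^*)\bigr),
\]
and the map $U\to U'$ that sends $m\otimes n$ to $\sum_i(m\otimes v_i)(n\otimes v_i^*)$.

We claim that this map identifies $U$ with the $GL(V)$-invariants of $U'$. Write $\mathbb{S}_\lambda$ for the Schur functor of a partition $\lambda$. Schur functors are cut out of tensor powers by idempotents of the rational group rings of the symmetric groups, so the Cauchy formula holds for arbitrary $C$-modules. It gives
\[
U=\bigoplus_\lambda\mathbb{S}_\lambda M\otimes_C\mathbb{S}_\lambda N,\qquad
U'=\bigoplus_{\lambda,\kappa}(\mathbb{S}_\lambda M\otimes_C\mathbb{S}_\kappa N)\otimes_\bQ(\mathbb{S}_\lambda V\otimes_\bQ\mathbb{S}_\kappa V^*).
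\]
On the $\lambda$th summand, the map $U\to U'$ is given, up to a nonzero rational scalar, by the identity element of $\mathbb{S}_\lambda V\otimes\mathbb{S}_\lambda V^*$. By Schur's lemma, its image consists of all the invariants. Its kernel is the sum of the terms for which $\lambda$ has more than $q$ rows. These terms vanish because $M$ is generated by $q$ elements. This proves the claim.

The Reynolds operator for $GL(V)$ is now a $U$-linear retraction of $U\to U'$. Let
\[
C'=U'\otimes_UC,
\]
where $U\to C$ is induced by $\beta$. Then $C\to C'$ is split injective. Define $b\colon X\otimes_CC'\to C'^q$ and $a\colon C'^q\to Y\otimes_CC'$ by
\[
b(x)=(x\otimes v_i)_i,\qquad \eta(a(e_i))=\eta\otimes v_i^*\qquad(x\in X,\ \eta\in Y^*),
\]
where the $e_i$ are the standard basis vectors. The definitions of $M$ and $N$ give $bh=0$ and $ga=0$, and the base change along $\beta$ gives $ab=f$.
\end{proof}

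\begin{proof}[Proof of Theorem~\ref{thm:comm}]
A factorization as in Lemma~\ref{lem:comm} is a shortening with $d=2$. Starting from the given algebra, apply the lemma countably many times, in such a way that every four-term complex of finitely generated free modules appearing at any stage is eventually treated. The transition maps are injective. The union $R$ is countable and has $\wdim R\leq 2$ by Lemma~\ref{lem:criterion}.

Now start from $\bQ[\epsilon]/(\epsilon^2)$. Then $\epsilon\neq 0$ in $R$, and the determinant shows that the unit $1+\epsilon t$ represents a nonzero element of $NK_1(R)$. By Theorem~\ref{thm:jensen} and Proposition~\ref{prop:sharp}, the global dimension of $R$ is exactly $3$.
\end{proof}

\end{document}
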